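\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qd}{\mathsf{d}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\hess}{\mathrm{D}^2}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
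\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{$p$-harmonic functions converge to\\ infinity-harmonic functions faster than $p^{-1/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in every dimension there is a $\delta>0$ such that the solutions of $\Delta_pu=0$ with Lipschitz Dirichlet data converge uniformly to the solution of $\Delta_\infty u=0$ at least as fast as $p^{-1/2-\delta}$.
The domain is an arbitrary bounded one and the gradient may vanish.
The previously published rates are $p^{-1/4}$ in general and $p^{-1/2}$ for solutions with positive gradient.
An explicit example shows that the exponent $1/2$ cannot be passed if Lebesgue measure is replaced by a comparable measure.
Our proof follows the gradient along the diffusion of the linearized equation.
If the error were of order $p^{-1/2}$, position and gradient together would behave like a Brownian motion on a Heisenberg-type group, and such a motion does not fit on the graph of a function.
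\end{abstract}

\section{Introduction}

Aronsson \cite{Ar} found the infinity-Laplace equation by sending $p\to\infty$ in the Dirichlet problem
\begin{align}\label{eq:p}
\begin{dcases}
\Delta_pu:=\dv(|\nabla u|^{p-2}\nabla u)=0&\text{in }\Omega,\\
u=g_p&\text{on }\partial\Omega,
\end{dcases}
\end{align}
where $\Omega\subset\R^d$ is a bounded domain. With $\Delta_\infty u:=\nabla u\cdot\hess u\,\nabla u$, the equation can be written as
\begin{align}\label{eq:viscous}
\Delta_\infty u+\eps|\nabla u|^2\Delta u=0,\qquad\eps=\frac1{p-2}.
\end{align}
Hence $p\to\infty$ is a vanishing viscosity limit, and the limit problem is
\begin{align}\label{eq:inf}
\begin{dcases}
\Delta_\infty u=0&\text{in }\Omega,\\
u=g_\infty&\text{on }\partial\Omega.
\end{dcases}
\end{align}
Uniform convergence of the solutions follows from the work of Bhattacharya, DiBenedetto and Manfredi \cite{BDM} and from Jensen's uniqueness theorem \cite{Je}.

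Bungert \cite{Bu} made this convergence quantitative. Using comparison with H\"older cones and the perturbation arguments of Armstrong and Smart \cite{AS}, he obtained the rate $p^{-1/4}$, and the rate $p^{-1/2}$ if the gradient of the limit is bounded away from zero. He also showed that no rate better than $p^{-1}$ is possible. Since then much has been learned about the regularity of the limit \cite{Xu,OAI} and of the approximations \cite{Ny}. To our knowledge, however, his rates are still the best published ones, and they are the ones quoted in \cite{Ny,BBM}.

The exponent $1/2$ is a familiar barrier. It is the classical vanishing viscosity exponent for Hamilton--Jacobi equations \cite{CL}. There it is optimal in general \cite{QSTY}, and it can be improved under convexity assumptions \cite{CD}. It is also a real barrier for weighted versions of \eqref{eq:p}, as Example~\ref{ex:weight} below shows. This leads to the question of the present paper:
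\begin{center}
Does the $p$-Laplace equation converge faster than a general\\ vanishing viscosity approximation?
\end{center}
We show that it does, by a power of $p$, in every dimension and without any assumption on the gradient or on the boundary.

The reason is the following. The derivative of $u$ with respect to $\eps$ is the expected integral of $|\nabla u|^2\Delta u$ along a diffusion $X$. An energy estimate says that $\hess u$ is at most of size $\eps^{-1/2}$ in mean square along $X$, which is where the exponent $1/2$ comes from. Now $P=\nabla u(X)$ is a martingale, and the main part of the noise of $X$ is $P\dd B$ with a scalar Brownian motion $B$. If the Hessian really had size $\eps^{-1/2}$ for a substantial fraction of the time, then on most time scales $P$ would contain a Brownian motion independent of $B$. The position would then be a L\'evy area, and the pair $(X,P)$ would spread out in more dimensions than $X$ alone has available. This is impossible because $P$ is a function of $X$.

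Most related to our argument, apart from \cite{Bu}, is the adjoint method of Evans \cite{Ev}, which Evans and Smart \cite{ES} applied to the infinity-Laplacian. Our energy estimates are of the type found in \cite{ES}, written in probabilistic language. For $\eps=0$ and smooth solutions the diffusion is the one which describes optimal play in tug-of-war \cite{PSSW,AB}. Chaintron and Daudin \cite{CD} pass the square root for uniformly convex Hamilton--Jacobi equations by an entropy estimate for the adjoint flow, which they combine with semiconcavity. No such one-sided bound is available here. We borrow the idea of adding up dimension scale by scale from the local entropy averages of Hochman and Shmerkin \cite{HS}, and we use Krylov's occupation estimate \cite{Kr} on the smallest scale. The main new ingredient is Theorem~\ref{thm:graph}, a statement about martingales which are confined to a graph.

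The paper is organized as follows. In Section~\ref{sec:setting} we fix the notation, state the main result, and give the example and two consequences. Section~\ref{sec:proof} contains the proof. Sections~\ref{sec:lemmas}--\ref{sec:graph} are purely probabilistic and lead to Theorem~\ref{thm:graph}. In Section~\ref{sec:linearized} we study the linearized equation, and in Section~\ref{sec:rates} we deduce the rate.

\section{Setting and main result}\label{sec:setting}

\subsection{Notation}

Throughout, $d\geq2$ and $\Omega\subset\R^d$ is a bounded domain with arbitrary boundary. We write $\|\cdot\|_\infty$ for the supremum norm on $\overline\Omega$. The symbol $|\cdot|$ denotes the Euclidean norm of vectors, the Frobenius norm of matrices, and the Lebesgue measure of sets. Symmetric matrices are ordered as quadratic forms, and a scalar stands for that multiple of the identity. Positive constants $C,c$ depend only on $d$ unless we say otherwise. The same holds for the meaning of ``large'' and ``small''.

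The bracket of a continuous martingale $M$ is the matrix $\langle M\rangle$. We work on a standard probability space with a filtration $(\F_s)$ satisfying the usual conditions. In particular, statements with deterministic data can be applied conditionally on $\F_s$.

\subsection{Solutions of the Dirichlet problems}

\begin{definition}
Let $g_p,g_\infty\in\mathrm C(\partial\Omega)$ and $p>d$. A function $u_p\in\mathrm C(\overline\Omega)\cap\mathrm W^{1,p}_{\rm loc}(\Omega)$ solves \eqref{eq:p} if it is a weak solution in $\Omega$ and equals $g_p$ on $\partial\Omega$. A function $u_\infty\in\mathrm C(\overline\Omega)$ solves \eqref{eq:inf} if it is a viscosity solution in $\Omega$ and equals $g_\infty$ on $\partial\Omega$.
\end{definition}

We use the following classical facts \cite{BDM,Je,Li1,Li2}. Both problems have unique solutions and satisfy the comparison principle. If $g_p=g_\infty$ is Lipschitz, then $u_p\to u_\infty$ uniformly. The function $|x-y|^{(p-d)/(p-1)}$ is $p$-harmonic for $x\neq y$.

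\subsection{Main result}

\begin{theorem}[Convergence rate]\label{thm:main}
For every $d\geq2$ there are $\delta=\delta(d)>0$ and $C=C(d)$ with the following property. Let $\Omega\subset\R^d$ be a bounded domain and $g_\infty$ be Lipschitz continuous. Let $u_p$ solve \eqref{eq:p} for some $p>d$ and let $u_\infty$ solve \eqref{eq:inf}. Then
\begin{align*}
\|u_p-u_\infty\|_\infty\leq C\Lip(g_\infty)\diam(\Omega)\,p^{-\frac12-\delta}+\max_{\partial\Omega}|g_p-g_\infty|.
\end{align*}
\end{theorem}

\begin{remark}[The exponent]
One step of the proof uses compactness, so $\delta$ is not explicit, and the proof gives a value which is very small for large $d$. We do not determine the optimal exponent. By Theorem~\ref{thm:main} and the example in \cite{Bu} it lies in $(\frac12,1]$.
\end{remark}

The next example shows that Theorem~\ref{thm:main} cannot follow from any argument which tolerates a bounded change of the measure.

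\begin{example}[Weights]\label{ex:weight}
Use the coordinates $x=e^\varrho(\cos\varphi,\sin\varphi)$ on the planar domain $\Omega:=\{\varrho^2+\varphi^2<1\}$, and let $\tilde\nabla$ be the gradient in $(\varrho,\varphi)$. For large $p$ put
\begin{align*}
\lambda:=(p-2)^{-1/2},\quad b:=\sqrt{4-(1-\lambda^2)^2},\quad a:=\frac b{1+\lambda^2},\quad z:=\frac\varphi\lambda+\frac\varrho{\lambda^2},
\end{align*}
and $u:=\varphi+\lambda\varrho+\lambda^3a\sin z$. These functions are Lipschitz uniformly in $p$. For a weight of the form $w=\mu(z)|\tilde\nabla u|^{2-p}$, the equation $\dv(w|\nabla u|^{p-2}\nabla u)=0$ reads $\tilde\nabla\cdot(e^{-\varrho/\lambda^2}\mu\tilde\nabla u)=0$, that is,
\begin{align*}
\big(\mu\,(2+b\cos z)\big)'=\mu\,(1+a\cos z).
\end{align*}
The mean of $(1+a\cos z)/(2+b\cos z)$ over a period is $\frac ab+(1-\frac{2a}b)(4-b^2)^{-1/2}=0$. So the solution with $\mu(0)=1$ is periodic. Since $b\to\sqrt3$ and $|\tilde\nabla u|^2=1+O(1/p)$, the weight $w$ is smooth and satisfies $c\leq w\leq C$.

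Let $u_\infty$ be infinity-harmonic with the same boundary values as $u$. The function $\psi:=\varphi+\lambda\varrho-\frac\lambda8(1-\varrho^2-\varphi^2)$ satisfies
\begin{align*}
e^{4\varrho}\Delta_\infty\psi=\tilde\nabla\psi\cdot\tilde\nabla^2\psi\,\tilde\nabla\psi-\psi_\varrho|\tilde\nabla\psi|^2=-\tfrac\lambda4(3+\varrho)+O(\lambda^2)<0.
\end{align*}
By comparison $u_\infty\leq\psi+2\lambda^3$. At $\varrho=\varphi=0$ this gives $u-u_\infty\geq\lambda/8-2\lambda^3\geq c\,p^{-1/2}$.
\end{example}

\subsection{Extensions of the main result}

If $g_p=g_\infty$ is only $\alpha$-H\"older continuous, then $\|u_p-u_\infty\|_\infty=O(p^{-\alpha(1/2+\delta)})$. Indeed, extend the datum to $\R^d$ and mollify it at scale $s$. This changes both solutions by $O(s^\alpha)$ and produces a Lipschitz constant $O(s^{\alpha-1})$. Now take $s=p^{-1/2-\delta}$.

Nystr\"om \cite[Theorem 1.1]{Ny} proved that for some $\alpha=\alpha(d)>0$ the $\mathrm C^{1,\alpha}$ norm of a $p$-harmonic function on a ball is bounded by its oscillation on the doubled ball, uniformly in $p\geq2$. For Lipschitz data $g_p=g_\infty$, interpolation with Theorem~\ref{thm:main} gives
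\begin{align*}
\sup_{\Omega'}|\nabla u_p-\nabla u_\infty|=O\big(p^{-(\frac12+\delta)\frac\alpha{1+\alpha}}\big)\qquad\text{for all }\Omega'\Subset\Omega.
\end{align*}
This more than doubles the exponent provided by \cite[Corollary 1.3]{Ny}.

\section{Proof of the main result}\label{sec:proof}

In the probabilistic part $(B,W)$ is a Brownian motion in $\R\times\R^d$ starting at zero. The processes $\kappa_s\in\R^d$ and $A_s\in\R^{d\times d}$ are bounded and progressively measurable, and $A_s$ is \emph{symmetric}. We consider
\begin{align}\label{eq:model}
\mathrm dP=\kappa\dd B+A\dd W,\qquad\mathrm dY=P\dd B+\kappa\dd s+\mathrm dW
\end{align}
with deterministic initial values, and we put $e_s:=|\kappa_s|^2+|A_s|^2$. Later $P$, $A$ and $Y$ will be the rescaled gradient, the rescaled Hessian, and an approximation of the rescaled position.

For an interval $I$ let $\kappa_I$ be the mean of $\kappa$ over $I$, and
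\begin{align*}
\Gamma(I):=\int_I\big[(\kappa-\kappa_I)\otimes(\kappa-\kappa_I)+A^2\big]\dd s.
\end{align*}
This matrix measures the part of $P$ which is not a multiple of $B$. It increases with $I$, because $v\cdot\Gamma(I)v=\min_{c\in\R}\int_I[(v\cdot\kappa-c)^2+|Av|^2]\dd s$.

We also fix a continuous map $F:O\to\R^d$ on an open set $O\subset\R\times\R^d$. For a time $S$ and a number $n$ we define the random open set
\begin{align*}
\Lambda^n_S:=\big\{(t,x)\in O:\ |t-B_S|<n^2,\ |F(t,x)-P_S|<n^2,\ |x-Y_S-(t-B_S)P_S|<n^2\big\}.
\end{align*}
It describes the piece of the graph of $F$ near the state of the process. The proof has four steps:
\begin{enumerate}
\item If $P$ fluctuates in a subspace which is known in advance, then $\Lambda_S^n$ is typically very small (Proposition~\ref{prop:core}).
\item If the process stays near the graph of $F$, then $\Lambda^n_S$ is typically not small. After finding the right subspace we conclude that $A$ is small most of the time (Theorem~\ref{thm:graph}).
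\item The diffusion of the linearized $p$-Laplace equation has the form \eqref{eq:model} on short time intervals. So it rarely visits points where the Hessian is of size $\eps^{-1/2}$.
\item This bounds $\partial_\eps u$ by $\eps^{-1/2+\delta}$, and we integrate in $\eps$.
\end{enumerate}

\subsection{Three lemmas}\label{sec:lemmas}

Let $1\leq k\leq d$. On $\R\times\R^k\times\R^k\times\R^{d-k}$ we use the group law
\begin{align*}
(t,\xi,y,\zeta)(t',\xi',y',\zeta'):=(t+t',\ \xi+\xi',\ y+y'+t'\xi,\ \zeta+\zeta')
\end{align*}
and the left-invariant quasi-distance
\begin{align*}
\qd(z,z'):=|t'-t|+|\xi'-\xi|+|y'-y-(t'-t)\xi|^{1/2}+|\zeta'-\zeta|.
\end{align*}
It satisfies $\qd(z,z'')\leq2\qd(z,z')+2\qd(z',z'')$. The set $\{z:\qd(z,z')<\varrho\}$ has volume proportional to $\varrho^Q$, where
\begin{align*}
Q:=1+d+2k.
\end{align*}

\begin{lemma}[Small balls]\label{lem:ball}
Let $q_1:=Q-\frac18$. There is $C_0=C_0(d)$ such that for every $m\in\mathbb N$ there is $\theta\in(0,1)$ with the following property. Let $i\in\{1,\dots,m\}$. Let $M=(M^1,M^2,M^3)$ be a continuous martingale in $\R\times\R^k\times\R^{d-k}$ with $M_0=0$, such that $M^1$ is a Brownian motion. Let $G$ be an event on which $\sup_{s\leq i}|\langle M\rangle_s-s\,\Id|\leq\theta$, and let $\mathsf r$ be a random vector with $\E[\one_G|\mathsf r|]\leq\theta$. Then $z:=(M^1_i,M^2_i,\int_0^iM^2\dd M^1+\mathsf r,M^3_i)$ satisfies
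\begin{align*}
\E\big[\one_G(1+\qd(z,z'))^{-q_1}\big]\leq C_0\,i^{-q_1/2}\qquad\text{for all }z'.
\end{align*}
\end{lemma}

\begin{proof}
If $M$ is a Brownian motion and $\mathsf r=0$, the law of $z$ is the heat kernel of a stratified group of homogeneous dimension $Q$. Its density is at most $Ci^{-Q/2}$ \cite[Chapter IV]{VSC}. Hence $\Prob(\qd(z,z')<\varrho)\leq C(\varrho/\sqrt i)^Q$. Since $q_1<Q$, the claim holds in this case with some constant, which we call $C_0/2$.

Suppose that the lemma fails for some $m$ along a sequence $\theta_j\to0$. We may assume that $i$ is fixed. In the $j$th counterexample put $\mathsf r=0$ outside $G$. Also stop $M$ when $|\langle M\rangle_s-s\,\Id|$ first exceeds $\theta_j$, and continue it by an independent Brownian motion. Nothing changes on $G$, and the bound on the bracket now holds everywhere.

By the martingale central limit theorem \cite[Theorem 7.1.4]{EK}, $M$ converges in law to a Brownian motion. Riemann sums approximate $\int M^2\dd M^1$ with mean square error at most $Cm(\text{mesh}+\theta_j)$. So $z$ converges in law to the heat kernel. Along a subsequence, the bounded functions $(1+\qd(\cdot,z'_j))^{-q_1}$ converge locally uniformly, either to a function of the same form or to zero. The expectations are therefore at most $\frac12C_0i^{-q_1/2}$ in the limit, which is a contradiction.
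\end{proof}

Given an integer $m\geq2$, we call $[lm^j,(l+1)m^j)$ with $l,j\in\mathbb N_0$ a \emph{grid interval}. Its \emph{children} are the $m$ grid intervals of length $m^{j-1}$ inside it. Let $n$ be a power of $m$ and $N=nm^J$. Each $S\in[0,N)$ determines the chain
\begin{align*}
[0,N)=I_0\supset I_1\supset\dots\supset I_J\ni S,\qquad|I_j|=Nm^{-j}.
\end{align*}
Let $\Sigma(I)$ be the mean over $I$ of a bounded measurable function with values in the positive semidefinite $(k+1)\times(k+1)$ matrices. Given $\ell\in\mathbb N$ and $\theta'\in(0,\frac13]$, we call $I_j$ with $j\leq J-\ell$ \emph{balanced} if $\Sigma(I_j)$ is invertible and
\begin{align}\label{eq:balanced}
(1-\theta')\Sigma(I_j)\leq\Sigma(I)\leq(1+\theta')\Sigma(I_j)
\end{align}
for all grid intervals $I\subset I_j$ of length $m^{-\ell}|I_j|$. By averaging, \eqref{eq:balanced} then also holds for the children of $I_j$.

\begin{lemma}[Most scales are balanced]\label{lem:balanced}
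Let $\eta>0$ and $L\geq1$. Consider the set of all $S\in[0,N)$ such that $\det\Sigma(I_J)>L^{-1}\det\Sigma(I_0)$ and at least $\eta J$ of the intervals $I_0,\dots,I_{J-\ell}$ are not balanced. Its measure is at most $\ell Le^{-c_1J}N$, where $c_1>0$ depends only on $d,m,\ell,\theta',\eta$.
\end{lemma}

\begin{proof}
If $\Sigma(I)$ is singular, then so are the means over all subintervals of $I$. So we may assume $\det\Sigma(I_0)>0$. Choose $S$ uniformly at random and put
\begin{align*}
\Phi_j:=\big(\det\Sigma(I_j)/\det\Sigma(I_0)\big)^{1/(2k+2)}.
\end{align*}
Every $\Sigma\geq0$ satisfies $(\det\Sigma)^{1/(2k+2)}\leq\frac12(1+\frac{\tr\Sigma}{k+1})$, with equality only for $\Sigma=\Id$. Conjugating by $\Sigma(I_j)^{-1/2}$, we see that $\Phi_j$ is a supermartingale.

The $m^\ell$-tuples of positive semidefinite matrices with mean $\Id$ form a compact set. Hence there is $c_2>0$ such that $\E[\Phi_{j+\ell}\mid I_j]\leq e^{-c_2}\Phi_j$ whenever $I_j$ is not balanced. Let $U_i$ count the unbalanced $I_j$ with $j\leq J-\ell$ and $j\equiv i$ modulo $\ell$. Then $\E[\Phi_Je^{c_2U_i}]\leq1$. On the set in question, $\Phi_J\geq1/L$ and $U_i\geq\eta J/\ell$ for some $i$. Markov's inequality finishes the proof.
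\end{proof}

The third lemma is a form of Krylov's estimate \cite[Chapter 2]{Kr}. We include the short transport proof in order to have the dependence on the drift explicit.

\begin{lemma}[Occupation estimate]\label{lem:krylov}
Let $\Xi$ be an It\^o process in $\R^{d+1}$ with bounded drift $\beta_s$ and bounded diffusion matrix $\alpha_s$. Let $\vartheta$ be a bounded stopping time and $\Lambda$ a bounded open set. Then
\begin{align*}
\E\int_0^\vartheta(\det\alpha_s)^{\frac1{d+1}}\one_\Lambda(\Xi_s)\dd s\leq C|\Lambda|^{\frac1{d+1}}\,\E\Big[|\Xi_\vartheta-\Xi_0|+\int_0^\vartheta|\beta_s|\dd s\Big].
\end{align*}
\end{lemma}

\begin{proof}
By the theorems of Brenier and McCann \cite[Theorems 2.12 and 4.8]{Vi}, there is a convex function $\psi$ whose gradient transports Lebesgue measure on $\Lambda$ to Lebesgue measure on the centered ball of equal volume. It can be taken $C|\Lambda|^{1/(d+1)}$-Lipschitz on $\R^{d+1}$, and its Alexandrov Hessian has determinant one almost everywhere in $\Lambda$.

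Let $\omega$ be a mollifier. Concavity of $\det^{1/(d+1)}$ gives $(\det\hess(\psi*\omega))^{1/(d+1)}\geq\one_\Lambda*\omega$. Apply It\^o's formula to $\psi*\omega$ and use $\tr(\alpha H)\geq(d+1)(\det\alpha\det H)^{1/(d+1)}$ for $H\geq0$. Then remove the mollification by Fatou's lemma.
\end{proof}

\subsection{Martingales with known active directions}\label{sec:core}

\begin{proposition}\label{prop:core}
There are integers $m\geq2$ and $\Theta\geq3$, depending only on $d$, with the following property. Let $n$ be a large power of $m$ and $N:=n^\Theta$. Let $V\subset\R^d$ be a subspace of dimension $k\geq1$, let $\Pi$ and $\Pi^\perp$ be the orthogonal projections onto $V$ and $V^\perp$, and let $\kappa_*\in V^\perp$. Call $S\in[0,N)$ \emph{admissible} if
\begin{itemize}
\item[(a)] $\int_0^N(|\Pi^\perp\kappa-\kappa_*|^2+|\Pi^\perp A|^2)\dd s\leq N^{-2}$;
\item[(b)] $\int_{I_j}e\dd s\leq n^2|I_j|$ for $j=0,\dots,J$;
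\item[(c)] the restriction $\Gamma_V(I_J)$ of the form $\Gamma(I_J)$ to $V$ is at least $n^{-5}$;
\item[(d)] $|\Lambda^n_S|\geq n^{-3(d+1)}$.
\end{itemize}
Then $\E|\{S:S\text{ is admissible}\}|\leq CN/n$.
\end{proposition}

\begin{proof}
Replace $P$, $Y$ and $F(t,x)$ by $P-P_0$, $Y-Y_0-BP_0$ and $F(t,x+Y_0+tP_0)-P_0$. This does not change $|\Lambda^n_S|$, so we may assume $P_0=Y_0=0$. By (a) and (b) we may also assume $|\kappa_*|\leq n+1$. We identify $V$ with $\R^k$ and $V^\perp$ with $\R^{d-k}$, and we put
\begin{align*}
\eta:=\frac1{300d},\qquad q:=Q-\frac14.
\end{align*}
The parameters are chosen in the following order, in each case for all $k$ at once. First $m\geq2/\eta$ is fixed in Step 3. Then $\theta$ is given by Lemma~\ref{lem:ball}, and $\gamma_0:=4dm/\theta^2$. Then $\theta'$ is chosen small and $\ell$ large in Step 2. Finally $\Theta$ is chosen large. The constants $C$ in this proof do not depend on these choices.

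\medskip\noindent\emph{Step 1: Good scales.}
Let $\Sigma(I)$ be the increment of $\langle(B,\Pi P)\rangle$ over $I$, divided by $|I|$. That is,
\begin{align*}
\Sigma(I)=\begin{pmatrix}1&(\Pi\kappa_I)^T\\ \Pi\kappa_I&\Pi\kappa_I\otimes\Pi\kappa_I+\Gamma_V(I)/|I|\end{pmatrix}.
\end{align*}
Thus $\Gamma_V(I)/|I|$ is a Schur complement of $\Sigma(I)$. It has the same determinant, and it inherits the inequalities \eqref{eq:balanced}.

For $1\leq j\leq J$ let $I_j^\circ$ be the first child of $I_{j-1}$. Let $i_j$ be the number of children of $I_{j-1}$ strictly between $I^\circ_j$ and $I_j$. We call $j$ \emph{late} if $i_j\geq\eta m$. We call $j$ \emph{good} if it is late, $I_{j-1}$ is balanced, and $\Gamma_V(I^\circ_j)\geq\gamma_0$.

For uniformly chosen $S$ the indices are late independently, each with probability at least $1-2\eta$. By Hoeffding's inequality, the set of $S$ with more than $3\eta J$ indices that are not late has measure at most $e^{-2\eta^2J}N$.

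If $S$ is admissible, then $\det\Sigma(I_J)\geq n^{-6k}$ and $\det\Sigma(I_0)\leq n^{2k}$. So Lemma~\ref{lem:balanced} applies to every path with $L=n^{9d}$.

If $I_{j-1}$ is balanced, then $\Gamma_V(I_{j-1})\geq2\Gamma_V(I_j)$ and $\Gamma_V(I^\circ_j)\geq\frac12\Gamma_V(I_j)$. By (c) and the monotonicity of $\Gamma$, the condition $\Gamma_V(I^\circ_j)\geq\gamma_0$ therefore fails for at most $6\log_2n$ of these indices.

Since $J=(\Theta-1)\log_mn$, we conclude for large $\Theta$: on every path, all admissible $S$ outside a set of measure $N/n$ have at least $(1-8\eta)J+1$ good indices. We call times with this many good indices \emph{regular}. It remains to prove that for each fixed $S$,
\begin{align}\label{eq:goal}
\Prob(S\text{ is admissible and regular})\leq C/n.
\end{align}

\medskip\noindent\emph{Step 2: Coordinates for a good scale.}
Fix $S$ and late indices $j_1<\dots<j_\nu$. Let $\mathcal A$ be the event that (a) and (b) hold and that all these indices are good. For $a=1,\dots,\nu$ let $s_a$ be the left endpoint of $I_{j_a}$ and $s^\circ_a$ the right endpoint of $I^\circ_{j_a}$. Put $s_{\nu+1}:=S$ and
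\begin{align*}
T_a:=|I_{j_a}|,\qquad\Sigma_a:=\Sigma(I^\circ_{j_a}),\qquad\Gamma_a:=\Gamma_V(I^\circ_{j_a}),\qquad\bar\kappa_a:=\Pi\kappa_{I^\circ_{j_a}}.
\end{align*}
The times are deterministic, with $s_a\leq s^\circ_{a+1}$ and $s_a-s^\circ_a=i_{j_a}T_a$. The last three quantities are $\F_{s^\circ_a}$-measurable. On $\{\Gamma_a\geq\gamma_0\}$ we define
\begin{align*}
L_a(t,\xi)&:=\big(T_a^{-1/2}t,\ \Gamma_a^{-1/2}(\xi-t\bar\kappa_a)\big),\\
\Psi_a(s,t,\xi,y,\zeta)&:=\Big(L_a(t,\xi),\ T_a^{-1/2}\Gamma_a^{-1/2}\big(y-\tfrac12(t^2+s)\bar\kappa_a\big),\ T_a^{-1/2}\zeta\Big),
\end{align*}
so that $L_a(T_a\Sigma_a)L_a^T=\Id$. For two such five-tuples let $\qd_a(\omega,\omega'):=\qd(\Psi_a\omega,\Psi_a\omega')$. Write $\Delta s,\Delta t,\Delta\xi,\Delta\zeta$ for the differences of the components, and $\Delta y:=y'-y-\xi\Delta t$. Then
\begin{equation}\label{eq:da}
\begin{split}
\qd_a(\omega,\omega')={}&T_a^{-1/2}(|\Delta t|+|\Delta\zeta|)+|\Gamma_a^{-1/2}(\Delta\xi-\bar\kappa_a\Delta t)|\\
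&+T_a^{-1/4}\big|\Gamma_a^{-1/2}\big(\Delta y-\tfrac12((\Delta t)^2+\Delta s)\bar\kappa_a\big)\big|^{1/2}.
\end{split}
\end{equation}
The state of the process is $\omega_s:=(s,B_s,\Pi P_s,\Pi Y_s,\Pi^\perp W_s)$. Given a starting time $s_0\geq s^\circ_a$, let $M_s$ be the increment of $(L_a(B,\Pi P),T_a^{-1/2}\Pi^\perp W)$ over $[s_0,s_0+T_as]$. It\^o's formula and \eqref{eq:model} give
\begin{equation}\label{eq:increment}
\begin{gathered}
(\Psi_a\omega_{s_0})^{-1}(\Psi_a\omega_{s_0+T_as})=\Big(M^1_s,\ M^2_s,\ \int_0^sM^2\dd M^1+\mathsf r_s,\ M^3_s\Big),\\
\mathsf r_s:=\langle M^1,M^2\rangle_s+T_a^{-1/2}\Gamma_a^{-1/2}\Pi(W_{s_0+T_as}-W_{s_0}).
\end{gathered}
\end{equation}
We claim that on $\mathcal A$ the following holds for each $a$:
\begin{itemize}
\item[(i)] $\Gamma_a\geq\gamma_0$;
\item[(ii)] for $s_0=s^\circ_a$ we have $|\langle M\rangle_s-s\,\Id|\leq\theta/2$ for all $s\leq i_{j_a}$;
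\item[(iii)] for $s_0=s_a$ we have $\langle(M^1,M^2)\rangle_s\leq2$ for all $s\leq(s_{a+1}-s_a)/T_a$;
\item[(iv)] $mT_{a+1}\Sigma_{a+1}\leq4T_a\Sigma_a$ if $a<\nu$.
\end{itemize}
Property (i) is part of the definition of a good index. Properties (iii) and (iv) follow from \eqref{eq:balanced}, because $[s_a,s_{a+1})$ and $I_{j_{a+1}-1}$ are contained in $I_{j_a}$.

In (ii), \eqref{eq:balanced} bounds the error in the block of $(M^1,M^2)$ by $C(m\theta'+m^{1-\ell})$. We fix $\theta'$ and $\ell$ so that this is at most $\theta/4$. Moreover $\langle M^3\rangle_s=s\,\Id$ and $\langle M^1,M^3\rangle=0$. The symmetry of $A$ gives $|A\Pi^\perp|=|\Pi^\perp A|$, and so (a) implies
\begin{align*}
|\langle M^2,M^3\rangle_s|\leq T_a^{-1/2}\int_{s^\circ_a}^{s_a}|A\Pi^\perp|\leq\sqrt m/N.
\end{align*}
This proves (ii) for large $n$.

\medskip\noindent\emph{Step 3: The probability of reaching a target.}
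Fix a deterministic target $\omega'=(S,t',\xi',y',\zeta')$. We say that it is \emph{reached} if the differences between $\omega_S$ and $\omega'$ satisfy
\begin{align*}
|\Delta t|+|\Delta\xi|+|\Delta y|+|\Delta\zeta|\leq n^6.
\end{align*}
Put $D_a:=\qd_a(\omega_{s_a},\omega')$ and $\chi_a:=\qd_a(\omega_{s_a},\omega_{s_{a+1}})$. For $a<\nu$ let $G_a\in\F_{s_{a+1}}$ be the event that (i), (iii), (iv) hold for $a$ and that (i), (ii) hold for $a+1$. Let $G_\nu$ be the event that (i) and (iii) hold for $\nu$.

Stop $M$ when the bound in (iii) first fails. Then \eqref{eq:increment} and the Burkholder--Davis--Gundy inequality give
\begin{align}\label{eq:chi}
\E[\one_{G_a}(1+\chi_a)^\gamma\mid\F_{s_a}]\leq C(d,\gamma)\qquad\text{for all }\gamma<\infty.
\end{align}
For $a<\nu$ we apply Lemma~\ref{lem:ball} conditionally on $\F_{s^\circ_{a+1}}$. Its hypothesis on $\mathsf r$ holds because $\theta/2+\sqrt{dm/\gamma_0}=\theta$. Since $j_{a+1}$ is late, we get
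\begin{align}\label{eq:smallball}
\E[\one_{G_a}(1+D_{a+1})^{-q_1}\mid\F_{s_a}]\leq Cm^{-q_1/2}.
\end{align}

Property (iv) says that $|L_av|\leq2m^{-1/2}|L_{a+1}v|$ for all $v$. Taking $v=(0,\xi)$ and $v=\sqrt{T_{a+1}}(1,\bar\kappa_{a+1})$ yields
\begin{align*}
|\Gamma_a^{-1/2}\xi|\leq2m^{-1/2}|\Gamma_{a+1}^{-1/2}\xi|,\qquad\sqrt{T_{a+1}}\,|\Gamma_a^{-1/2}(\bar\kappa_{a+1}-\bar\kappa_a)|\leq2m^{-1/2}.
\end{align*}
We also have $0\leq S-s_{a+1}\leq T_{a+1}\leq T_a/m$. Inserting all this in \eqref{eq:da} gives $\qd_a(\omega_{s_{a+1}},\omega')\leq Cm^{-1/2}(1+D_{a+1})$. Therefore, on $G_a$,
\begin{align*}
1+D_a\leq C\big(1+\chi_a+m^{-1/2}(1+D_{a+1})\big).
\end{align*}
Since $q<q_1$, H\"older's inequality with \eqref{eq:chi} and \eqref{eq:smallball} shows that the $\F_{s_{a+1}}$-measurable variables
\begin{align*}
Z_a:=\one_{G_a}\Big(\frac{1+D_a}{1+D_{a+1}}\Big)^q\qquad\text{satisfy}\qquad\E[Z_a\mid\F_{s_a}]\leq C_1m^{-q/2}.
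\end{align*}
Here $C_1\geq1$ depends only on $d$. We now fix $m$ so that $m^{1/16}\geq2C_1$.

On $\mathcal A$ we have $T_\nu\geq1$ and $\Gamma_\nu\geq1$, and (b) with \eqref{eq:balanced} gives $|\bar\kappa_\nu|\leq Cn$. If the target is reached, then \eqref{eq:da} gives $\qd_\nu(\omega_S,\omega')\leq Cn^7$. In that case
\begin{align*}
1\leq(1+D_1)^q=(1+D_\nu)^q\prod_{a<\nu}Z_a\leq Cn^{7Q}\one_{G_\nu}(1+\chi_\nu)^q\prod_{a<\nu}Z_a.
\end{align*}
Taking conditional expectations one after the other, we obtain
\begin{align*}
\Prob(\mathcal A\text{ and }\omega'\text{ is reached})\leq Cn^{7Q}(C_1m^{-q/2})^{\nu-1}.
\end{align*}
Now sum over the at most $2^J$ sets of indices with $\nu-1\geq(1-8\eta)J$. We have $(2C_1)^J\leq m^{J/16}$ and $m^J=N/n$. Since $4\eta q\leq\frac1{16}$, we also have $\frac12q(1-8\eta)-\frac1{16}\geq\frac Q2-\frac14$. The result is
\begin{align}\label{eq:target}
\Prob(S\text{ is admissible and regular, and }\omega'\text{ is reached})\leq Cn^{8Q}N^{\frac14-\frac Q2}.
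\end{align}

\medskip\noindent\emph{Step 4: Counting the targets.}
Let $\mathcal B$ be the event that
\begin{gather*}
|B_S|+|W_S|\leq n\sqrt N,\qquad|P_S|\leq n^2\sqrt N,\qquad|Y_S|\leq n^2N,\\
|\Pi^\perp P_S-B_S\kappa_*|\leq1,\qquad\big|\Pi^\perp Y_S-\tfrac12(B_S^2+S)\kappa_*-\Pi^\perp W_S\big|\leq1.
\end{gather*}
Set $\kappa$ and $A$ to zero from the moment when $\int e$ reaches $n^2N$. For the modified processes, the first three quantities have expectations at most $C\sqrt N$, $n\sqrt N$ and $CnN$. Similarly, put $\Pi^\perp\kappa=\kappa_*$ and $\Pi^\perp A=0$ from the moment when the integral in (a) reaches $N^{-2}$. Then the last two quantities have expectations at most $2N^{-1/2}$. Neither modification affects paths which satisfy (a) and (b). By Markov's inequality,
\begin{align*}
\Prob(S\text{ is admissible and }\mathcal B\text{ fails})\leq C/n.
\end{align*}

To each $(t,x)\in O$ we attach the deterministic target
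\begin{align*}
\omega'(t,x):=\big(S,\ t,\ \Pi F(t,x),\ \Pi x,\ \Pi^\perp x-\tfrac12(t^2+S)\kappa_*\big).
\end{align*}
Suppose that $\mathcal B$ holds and $(t,x)\in\Lambda^n_S$. Then $|\Delta t|,|\Delta\xi|,|\Delta y|\leq n^2$. Using $\frac12(t^2-B_S^2)=B_S\Delta t+\frac12(\Delta t)^2$ we also get $|\Delta\zeta|\leq2n^2+1+\frac12n^4|\kappa_*|$. So $\omega'(t,x)$ is reached. Moreover $(t,x)$ belongs to the deterministic set
\begin{align*}
\big\{|t|\leq n^3\sqrt N,\quad|\Pi x|\leq n^5N,\quad|\Pi^\perp x-\tfrac12(t^2+S)\kappa_*|\leq n^7\sqrt N\big\}.
\end{align*}
Its volume is at most $Cn^{7(d+1)}N^{(1+d+k)/2}=Cn^{7(d+1)}N^{(Q-k)/2}$. We integrate \eqref{eq:target} over the part of this set that lies in $O$, and use $k\geq1$. This gives
\begin{align*}
\E\big[\one_{\{S\text{ admissible and regular}\}\cap\mathcal B}\,|\Lambda^n_S|\big]\leq Cn^{8Q+7(d+1)}N^{-1/4}.
\end{align*}
By (d), the event on the left has probability at most $Cn^{8Q+10(d+1)}N^{-1/4}$. This is at most $C/n$ for large $\Theta$, which proves \eqref{eq:goal}.
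\end{proof}

\subsection{Martingales on a graph}\label{sec:graph}

From now on $m$ and $\Theta$ are as in Proposition~\ref{prop:core}, and $K:=(2\Theta)^d$.

\begin{theorem}[Martingales on a graph are mostly inactive]\label{thm:graph}
Let $n$ be a large power of $m$ and $N_*:=n^K$. Let $\tau\leq N_*$ be a stopping time with $\int_0^\tau e\dd s\leq nN_*$. Let $X$ satisfy
\begin{align*}
\mathrm dX=P\dd B+\sigma\dd W+(\kappa+b)\dd s
\end{align*}
up to time $\tau$, where $\sigma_s\in\R$ and $b_s\in\R^d$ are progressively measurable. Assume that for all $s<\tau$,
\begin{align*}
(B_s,X_s)\in O,\qquad P_s=F(B_s,X_s),\qquad|X_s-Y_s|\leq1,\qquad|\sigma_s-1|\leq\tfrac12,\qquad|b_s|\leq|A_s|.
\end{align*}
Then $\E|\{s<\tau:|A_s|\geq1/n\}|\leq CN_*/n$.
\end{theorem}

\begin{proof}
Set $\kappa$ and $A$ to zero after $\tau$. We remove several random sets of times $S$, each of expected measure at most $CN_*/n$, until no $S<\tau$ with $|A_S|\geq1/n$ is left.

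\medskip\noindent\emph{Step 1: Times of large energy.}
Remove the times $S\geq\tau-1$ and the times with $\int_S^{S+1}e\geq n^2$. Also remove every grid interval $I\subset[0,N_*)$ with $\int_Ie>n^2|I|$. The maximal such intervals are disjoint. So the energy bound shows that the removed measure is at most $1+2N_*/n$.

\medskip\noindent\emph{Step 2: Times at which $\Lambda^n_S$ is small.}
Fix $S$ and work on $\{S<\tau\}$. Let $\vartheta$ be the first time $s\geq S$ at which $s=S+1$, or $s=\tau$, or $\int_S^se=n^2$, or $(B_s,X_s)\notin\Lambda^n_S$. Consider
\begin{align*}
\Xi_s:=\big(B_s-B_S,\ X_s-Y_S-(B_s-B_S)P_S\big).
\end{align*}
It is the image of $(B_s,X_s)$ under a volume preserving affine map which sends $\Lambda^n_S$ into the ball of radius $2n^2$. Its diffusion matrix has determinant $\sigma^{2d}\geq4^{-d}$, and its drift satisfies $\int_S^\vartheta|\kappa+b|\leq2n$. Lemma~\ref{lem:krylov} gives $\E[\vartheta-S\mid\F_S]\leq Cn^2|\Lambda^n_S|^{1/(d+1)}$. Hence
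\begin{align*}
\Prob\big(S<\tau,\ \vartheta=S+1,\ |\Lambda^n_S|<n^{-3(d+1)}\big)\leq C/n.
\end{align*}
If $S$ survived Step 1 and $\vartheta<S+1$, then $|\Xi_\vartheta|\geq n^2$ or $|P_\vartheta-P_S|\geq n^2$. Here we used $P=F(B,X)$. Both quantities have second moments at most $Cn^2$, so this has probability at most $C/n^2$. Integrating in $S$, we may remove all times with $|\Lambda^n_S|<n^{-3(d+1)}$.

\medskip\noindent\emph{Step 3: A range of scales on which no new direction becomes active.}
Put $n_i:=n^{(2\Theta)^i}$ for $0\leq i\leq d$, so that $n_d=N_*$. Let $I^i(S)$ be the grid interval of length $n_i$ which contains $S$. Let $k_i(S)$ be the number of eigenvalues of $\Gamma(I^i(S))$ which exceed $n_i^{-4}$. By the monotonicity of $\Gamma$ we have $k_0\leq k_1\leq\dots\leq k_d\leq d$.

If $k_0(S)=0$, then $\int_{I^0(S)}|A|^2\leq dn^{-4}$. So the times with $|A|\geq1/n$ fill at most a fraction $dn^{-3}$ of $I^0(S)$, and we remove them. For each remaining $S$ with $|A_S|\geq1/n$ there are $i<d$ and $k\geq1$ with
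\begin{align}\label{eq:gap}
k_i(S)=k_{i+1}(S)=k.
\end{align}
It suffices to treat each pair $(i,k)$ separately.

\medskip\noindent\emph{Step 4: Reading off the active directions from the past.}
Put $N:=n_i^\Theta$, so that $n_{i+1}=N^2$. Fix a grid interval $[s_0,s_0+N^2)$ and define
\begin{align*}
H_l:=\Gamma([s_0,s_0+lN))+N^{-8}\Id,\qquad1\leq l\leq N.
\end{align*}
These matrices increase with $l$. Unless the whole interval was removed in Step 1, they are bounded by $N^4$. If $H_{l+1}\leq2H_l$ fails, then $\det H_{l+1}\geq2\det H_l$. So this happens for at most $C\log N$ values of $l$. We remove the intervals $I(l):=[s_0+lN,s_0+(l+1)N)$ for these $l$ and for $l=0$. They make up a fraction of at most $CN^{-1}\log N\leq C/n$.

For every $1\leq l<N$ let $V$ be a measurable choice of the span of $k$ leading eigenvectors of $H_l$. Let $\kappa_*$ be the mean of $\Pi^\perp\kappa$ over $[s_0,s_0+lN)$. Both are known at the left endpoint of $I(l)$. We claim that every remaining $S\in I(l)$ with \eqref{eq:gap} is admissible in the sense of Proposition~\ref{prop:core}, applied on $I(l)$ with $n_i$ in place of $n$.

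Since $k_{i+1}(S)=k$, we have $H_l\leq2N^{-8}$ on $V^\perp$. Hence $H_{l+1}\leq4N^{-8}$ on $V^\perp$. With $\bar\kappa$ the mean of $\kappa$ over $[s_0,s_0+(l+1)N)$, this gives
\begin{align*}
\int_{s_0}^{s_0+(l+1)N}\big(|\Pi^\perp(\kappa-\bar\kappa)|^2+|\Pi^\perp A|^2\big)\dd s\leq4dN^{-8}.
\end{align*}
Jensen's inequality then yields $lN|\kappa_*-\Pi^\perp\bar\kappa|^2\leq4dN^{-8}$, and (a) follows.

Next let $\Gamma:=\Gamma(I^i(S))$. By (a), $\tr(\Gamma^{1/2}\Pi^\perp\Gamma^{1/2})\leq N^{-2}$. Since $k_i(S)=k$, the matrix $\Gamma^{1/2}\Pi\Gamma^{1/2}=\Gamma-\Gamma^{1/2}\Pi^\perp\Gamma^{1/2}$ has $k$ eigenvalues above $n_i^{-4}-N^{-2}\geq n_i^{-5}$. Its nonzero eigenvalues are those of $\Pi\Gamma\Pi$, so (c) holds. Finally, (b) follows from Step 1, and (d) follows from Step 2 because $\Lambda^{n_i}_S\supset\Lambda^n_S$.

Now apply Proposition~\ref{prop:core} conditionally on $\F_{s_0+lN}$, after shifting time and the variable $t$. The remaining times in $I(l)$ with \eqref{eq:gap} have expected measure at most $CN/n$. Summing over $l$ and $s_0$ completes the proof.
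\end{proof}

\subsection{The linearized equation}\label{sec:linearized}

We return to the $p$-Laplacian. Assume that $0\in\Omega$ and $\diam\Omega=1$, and that $g:\R^d\to\R$ is $1$-Lipschitz. Let $p$ be large and $r:=p^{-4}$.

We first replace $\Omega$ by a smooth set. Take the union of all cubes of a grid of side $r$ which have distance at least $2r$ from $\R^d\setminus\Omega$. Let $\psi$ be its indicator function, convolved with a fixed mollifier scaled to radius $r$. After scaling by $1/r$ and translating, $\psi$ agrees near each cube with one of finitely many smooth functions. By Sard's theorem these have a common regular value $c_*\in(0,1)$, which depends only on $d$. The set $U:=\{\psi>c_*\}\Subset\Omega$ is smooth and contains all points of $\Omega$ with $\dist(x,\partial\Omega)\geq Cr$. It has an exterior ball of radius $r':=cr$ at each boundary point.

Let $\tilde g$ be the mollification of $g$ at scale $r$. Then $|\tilde g-g|\leq r$, $|\nabla\tilde g|\leq1$ and $|\hess\tilde g|\leq C/r$. For $\frac1{2p-2}\leq\eps\leq\frac1{p-2}$ and $0<h\leq p^{-5}$ consider the following regularization of \eqref{eq:viscous}:
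\begin{align}\label{eq:regularized}
\Delta_\infty v+\eps(|\nabla v|^2+h^2)\Delta v=0\quad\text{in }U,\qquad v=\tilde g\quad\text{on }\partial U.
\end{align}
It is the Euler--Lagrange equation of $\int(|\nabla v|^2+h^2)^{1+1/(2\eps)}$. After division by $|\nabla v|^2+h^2$ it is uniformly elliptic with smooth coefficients. So it satisfies the comparison principle and has a unique solution $v\in\mathrm C^\infty(\overline U)$ \cite[Chapters 10--15]{GT}. We write
\begin{align*}
\mathsf P:=\nabla v,\qquad H:=\hess v,\qquad R:=(|\mathsf P|^2+h^2)^{1/2},\qquad\En:=|H\mathsf P|^2+\eps R^2|H|^2.
\end{align*}
The linearized operator is
\begin{align*}
\Lin\phi:=\mathsf P\cdot\hess\phi\,\mathsf P+\eps R^2\Delta\phi+2\big(H\mathsf P+\eps(\tr H)\mathsf P\big)\cdot\nabla\phi.
\end{align*}
It has no term of order zero. By the implicit function theorem, $v$ is a $\mathrm C^1$ function of $\eps$ with values in $\mathrm C^{2,\alpha}(\overline U)$. Differentiating \eqref{eq:regularized} gives
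\begin{align}\label{eq:derivatives}
\Lin\mathsf P=0,\qquad\Lin\partial_\eps v=-R^2\tr H\quad\text{in }U,\qquad\partial_\eps v=0\quad\text{on }\partial U.
\end{align}

\begin{lemma}\label{lem:gradient}
We have $R\leq C$ in $U$.
\end{lemma}

\begin{proof}
Let $\beta:=1-2d\eps$ and $y\in\partial U$. In $U$ the function $w:=|x-y|^\beta$ satisfies $|\nabla w|\geq\beta\geq h$. Hence the left-hand side of \eqref{eq:regularized} for $w$ is at most $|\nabla w|^3|x-y|^{-1}(\beta-1+2d\eps)=0$. Since $|x-y|\leq|x-y|^\beta$ on $\overline U$, comparison gives $|v(x)-\tilde g(y)|\leq|x-y|^\beta$. Thus $|v-\tilde g|\leq2\dist(\cdot,\partial U)^\beta$.

Let $z$ be the center of an exterior ball. On $U\cap\{|x-z|\leq2r'\}$ we get $|v-\tilde g|\leq2(r')^\beta\leq Cr'$, because $\eps\log(1/r')\leq C$. On this set consider
\begin{align*}
w:=\tilde g+Lr'\phi(|x-z|/r'-1),\qquad\phi(t):=2t-t^2/2,\qquad L\geq2.
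\end{align*}
The radial component of $\nabla w$ lies in $[L/2,3L]$, and the tangential component has length at most $1$. The left-hand side of \eqref{eq:regularized} for $w$ is therefore at most $(-L^3/4+CL^2+C\eps L^3)/r'$. For large $L$ and small $\eps$, $w$ is a supersolution which dominates $v$ on the boundary of the set. It equals $v$ where the ball touches $\partial U$. The same works from below, so $|\nabla v|\leq C$ on $\partial U$. The maximum principle for $\Lin\mathsf P=0$ extends the bound to $U$.
\end{proof}

Let $X$ be the diffusion with generator $\frac12\Lin$, started at $x\in U$, and let $\tau$ be its exit time from $U$. By ellipticity $\E_x\tau<\infty$. With all coefficients evaluated at $X_s$, It\^o's formula and \eqref{eq:derivatives} give
\begin{equation}\label{eq:sde}
\begin{aligned}
\mathrm dX&=\mathsf P\dd B+\sqrt\eps R\dd W+\big(H\mathsf P+\eps(\tr H)\mathsf P\big)\dd s,\\
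\mathrm d\mathsf P&=H\mathsf P\dd B+\sqrt\eps RH\dd W.
\end{aligned}
\end{equation}
In particular the trace of $\langle\mathsf P\rangle$ is $\int\En\dd s$. We also obtain
\begin{align}\label{eq:representation}
\partial_\eps v(x)=\frac12\E_x\int_0^\tau R^2\tr H\dd s.
\end{align}

\begin{lemma}[Energy estimates]\label{lem:energy}
For all $x\in U$ we have $\E_x\int_0^\tau(R^{11/4}+R^{-7/4}\En+\En)\dd s\leq C$.
\end{lemma}

\begin{proof}
Put $\mathsf G(f):=(\mathsf P\cdot\nabla f)^2+\eps R^2|\nabla f|^2$. From $\Lin\mathsf P=0$ we get $\Lin R^2=2\En$. Since $\nabla R=H\mathsf P/R$, equation \eqref{eq:regularized} gives
\begin{align*}
\mathsf G(R)=\eps^2R^2(\tr H)^2+\eps|H\mathsf P|^2\leq d\eps\En.
\end{align*}
For $0<\gamma\leq1$ it follows that
\begin{align}\label{eq:powers}
\Lin R^\gamma=\gamma R^{\gamma-2}\big(\En-(2-\gamma)\mathsf G(R)\big)\geq\tfrac\gamma2R^{\gamma-2}\En.
\end{align}
Next, $\Lin|x|^2\geq2(|\mathsf P|^2+\eps R^2)-C\sqrt\En$, $\mathsf G(|x|^2)\leq8R^2$ and $\mathsf G(R^{1/2})\leq\En/R$.

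We also have $|\mathsf P|^2+\eps R^2\geq cR^{9/4}$. For $|\mathsf P|\geq h$ this follows from Lemma~\ref{lem:gradient}. For $|\mathsf P|<h$ it follows from $R^{1/4}\leq2\eps$, which holds because $h\leq\eps^4$. The product rule and Young's inequality now give
\begin{align*}
\Lin(|x|^2R^{1/2})\geq2cR^{11/4}-CR^{1/2}\sqrt\En\geq cR^{11/4}-CR^{-7/4}\En.
\end{align*}
By \eqref{eq:powers}, the bounded function $f:=|x|^2R^{1/2}+CR^{1/4}$ satisfies $\Lin f\geq c(R^{11/4}+R^{-7/4}\En)$. Apply It\^o's formula to $f$, and note that $\En\leq CR^{-7/4}\En$.
\end{proof}

Together with \eqref{eq:representation} and the Cauchy--Schwarz inequality, this lemma already gives $|\partial_\eps v|\leq C\eps^{-1/2}$. The improvement comes from Theorem~\ref{thm:graph}.

\subsection{Convergence rates}\label{sec:rates}

Let $n$ be the largest power of $m$ with $N_*=n^K\leq\eps^{-1/4}$. Put $\rho:=n^{1/4}$ and
\begin{align*}
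\mathcal H:=\{x\in U:\ R\geq\rho^{-1},\ \sqrt\eps\,|H|\geq\rho^{-2}\}.
\end{align*}

\begin{proposition}[Large Hessians are rarely visited]\label{prop:rare}
For all $x\in U$ we have $\E_x\int_0^\tau\one_{\mathcal H}(X_s)\dd s\leq C/\rho$.
\end{proposition}

\begin{proof}
Let $T:=\eps N_*\leq\eps^{3/4}\leq1/n$ and $\mathfrak e(x):=\E_x\int_0^{T\wedge\tau}\En\dd s$. We first show that for all $x\in U$,
\begin{align}\label{eq:local}
\E_x\int_0^{T\wedge\tau}\one_{\mathcal H}\dd s\leq\frac Cn\Big(T\,\one_{\{R(x)\geq1/(2\rho)\}}+\rho^2\mathfrak e(x)\Big).
\end{align}
Put $R_0:=R(x)$. If $R_0<1/(2\rho)$, then $\mathsf P$ must move by $1/(2\rho)$ before $X$ can enter $\mathcal H$. By Doob's inequality this happens before time $T\wedge\tau$ with probability at most $4\rho^2\mathfrak e(x)$. This gives \eqref{eq:local}.

Now let $R_0\geq1/(2\rho)$. We rescale by
\begin{align*}
(\tilde B_s,\tilde W_s):=\frac{(B_{\eps s},W_{\eps s})}{\sqrt\eps},\qquad\tilde X_s:=\frac{X_{\eps s}}{\eps R_0},\qquad P_s:=\frac{\mathsf P(X_{\eps s})}{\sqrt\eps R_0}.
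\end{align*}
Then \eqref{eq:sde} takes the form required in Theorem~\ref{thm:graph}, with
\begin{align*}
\kappa=\frac{H\mathsf P}{R_0},\qquad A=\frac{\sqrt\eps RH}{R_0},\qquad\sigma=\frac R{R_0},\qquad b=\frac{\eps(\tr H)\mathsf P}{R_0},\qquad F(t,y)=\frac{\nabla v(\eps R_0y)}{\sqrt\eps R_0}.
\end{align*}
The matrix $A$ is symmetric, $e=\En/R_0^2$, and $|b|\leq\sqrt{d\eps}\,|A|$. Let $Y$ solve \eqref{eq:model} with $Y_0=\tilde X_0$. Let $\tilde\tau$ be the minimum of $N_*$, $\tau/\eps$ and the first time at which one of the following occurs:
\begin{align*}
\int_0^se=nN_*,\qquad|\sigma_s-1|=\eps^{1/4},\qquad|\tilde X_s-Y_s|=1.
\end{align*}

We estimate the probability that $\tilde\tau$ is caused by each of these three events. For the first, $\E\int_0^{\tilde\tau}e\leq\mathfrak e(x)/(\eps R_0^2)$, so the probability is at most $4\rho^2\mathfrak e(x)/(nT)$. For the second, $\mathsf P$ must move by $\eps^{1/4}R_0$. The probability is at most $4\rho^2\eps^{-1/2}\mathfrak e(x)\leq4\rho^2\mathfrak e(x)/(nT)$. For the third, $\tilde X-Y=\int(\sigma-1)\dd\tilde W+\int b\dd s$. The probability is at most
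\begin{align*}
\E|\tilde X_{\tilde\tau}-Y_{\tilde\tau}|^2\leq2d\eps^{1/2}N_*+2d\eps nN_*^2\leq C/n.
\end{align*}
Together these events contribute at most $C(T+\rho^2\mathfrak e(x))/n$ to the left-hand side of \eqref{eq:local}.

If $s<\tilde\tau$ and $X_{\eps s}\in\mathcal H$, then $|A_s|\geq\frac12\rho^{-2}\geq1/n$. By Theorem~\ref{thm:graph}, the times before $\eps\tilde\tau$ contribute at most $C\eps N_*/n=CT/n$. This proves \eqref{eq:local}.

Finally, evaluate \eqref{eq:local} at $X_s$, integrate over $s\in(0,\tau)$, and take expectations. The Markov property and Lemma~\ref{lem:energy} give
\begin{align*}
\E_x\int_0^\tau\min(s,T)\,\one_{\mathcal H}(X_s)\dd s\leq\frac{CT}n\big(\rho^{11/4}+\rho^2\big).
\end{align*}
Hence $\E_x\int_0^\tau\one_{\mathcal H}\dd s\leq T+C\rho^3/n\leq C/\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the comparison principle we may assume $g_p=g_\infty=g$. After scaling, translating and extending $g$, we are in the setting of Section~\ref{sec:linearized}. For bounded $p$ the claim follows from the maximum principle, so let $p$ be large.

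We split the integral in \eqref{eq:representation} into three parts and use Lemma~\ref{lem:energy} in each. On $\{R<\rho^{-1}\}$,
\begin{align*}
\sqrt\eps R^2|H|\leq\rho^{-1/2}R^{11/8}(R^{-7/4}\En)^{1/2},
\end{align*}
and the expected integral is at most $C\rho^{-1/2}$. On $\{R\geq\rho^{-1}\}\setminus\mathcal H$,
\begin{align*}
\sqrt\eps R^2|H|\leq\rho^{-2}R^2\leq\rho^{-5/4}R^{11/4}.
\end{align*}
On $\mathcal H$ we have $\sqrt\eps R^2|H|\leq C\sqrt\En$. By the Cauchy--Schwarz inequality and Proposition~\ref{prop:rare}, this part contributes at most $C\rho^{-1/2}$. Since $n\geq\eps^{-1/(4K)}/m$, we arrive at
\begin{align*}
|\partial_\eps v|\leq C\eps^{-1/2}n^{-1/8}\leq C\eps^{-\frac12+\delta},\qquad\delta:=\frac1{32K},
\end{align*}
uniformly in $h$.

For $\tilde p\in\{p,2p\}$ let $v_{\tilde p}$ be the $\tilde p$-harmonic function in $U$ with boundary values $\tilde g$. As $h\to0$, the solutions of \eqref{eq:regularized} with $\eps=1/(\tilde p-2)$ converge uniformly to $v_{\tilde p}$. Indeed, they are equi-Lipschitz by Lemma~\ref{lem:gradient}, and every limit minimizes $\int_U|\nabla v|^{\tilde p}$. Integrating the bound on $\partial_\eps v$ therefore gives
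\begin{align*}
\sup_U|v_p-v_{2p}|\leq Cp^{-\frac12-\delta}.
\end{align*}

Comparison with $g(y)\pm|x-y|^{(\tilde p-d)/(\tilde p-1)}$ for $y\in\partial\Omega$ shows that $|u_{\tilde p}-g|\leq Cr^{1/2}=Cp^{-2}$ on $\overline\Omega\setminus U$. By the comparison principle, $|u_{\tilde p}-v_{\tilde p}|\leq Cp^{-2}$ in $U$. Consequently
\begin{align*}
\|u_p-u_{2p}\|_\infty\leq Cp^{-\frac12-\delta}
\end{align*}
for all large $p$. We sum this estimate along $p,2p,4p,\dots$ and use that $u_{2^jp}\to u_\infty$ uniformly.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AS} S. N. Armstrong and C. K. Smart, A finite difference approach to the infinity Laplace equation and tug-of-war games, \emph{Trans. Amer. Math. Soc.} 364 (2012), 595--636.

\bibitem{Ar} G. Aronsson, Extension of functions satisfying Lipschitz conditions, \emph{Ark. Mat.} 6 (1967), 551--561.

\bibitem{AB} R. Atar and A. Budhiraja, On near optimal trajectories for a game associated with the $\infty$-Laplacian, \emph{Probab. Theory Related Fields} 151 (2011), 509--528.

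\bibitem{BDM} T. Bhattacharya, E. DiBenedetto and J. Manfredi, Limits as $p\to\infty$ of $\Delta_pu_p=f$ and related extremal problems, \emph{Rend. Sem. Mat. Univ. Politec. Torino}, special issue (1989), 15--68.

\bibitem{BBM} F. Bozorgnia, M. Bayrami-Aminlouee and K. Mamayusupov, A quantitative convergence rate for torsional creep to the distance function as $p$ tends to infinity, arXiv:2609.06534.

\bibitem{Bu} L. Bungert, The convergence rate of $p$-harmonic to infinity-harmonic functions, \emph{Comm. Partial Differential Equations} 48 (2023); arXiv:2302.08462.

\bibitem{CD} L.-P. Chaintron and S. Daudin, Optimal rate of convergence in the vanishing viscosity for uniformly convex Hamilton--Jacobi equations, arXiv:2506.13255.

\bibitem{CL} M. G. Crandall and P.-L. Lions, Two approximations of solutions of Hamilton--Jacobi equations, \emph{Math. Comp.} 43 (1984), 1--19.

\bibitem{EK} S. N. Ethier and T. G. Kurtz, \emph{Markov Processes: Characterization and Convergence}, Wiley, 1986.

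\bibitem{Ev} L. C. Evans, Adjoint and compensated compactness methods for Hamilton--Jacobi PDE, \emph{Arch. Ration. Mech. Anal.} 197 (2010), 1053--1088.

\bibitem{ES} L. C. Evans and C. K. Smart, Adjoint methods for the infinity Laplacian partial differential equation, \emph{Arch. Ration. Mech. Anal.} 201 (2011), 87--113.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{HS} M. Hochman and P. Shmerkin, Local entropy averages and projections of fractal measures, \emph{Ann. of Math.} 175 (2012), 1001--1059.

\bibitem{Je} R. Jensen, Uniqueness of Lipschitz extensions: minimizing the sup norm of the gradient, \emph{Arch. Ration. Mech. Anal.} 123 (1993), 51--74.

\bibitem{Kr} N. V. Krylov, \emph{Controlled Diffusion Processes}, Springer, 1980.

\bibitem{Li1} P. Lindqvist, \emph{Notes on the Infinity Laplace Equation}, Springer, 2016.

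\bibitem{Li2} P. Lindqvist, \emph{Notes on the Stationary $p$-Laplace Equation}, Springer, 2019.

\bibitem{Ny} K. Nystr\"om, Uniform interior estimates for $p$-harmonic gradients, arXiv:2612.26771.

\bibitem{OAI} OpenAI, Uniform interior $C^{1,\alpha}$ estimates for infinity-harmonic functions, preprint, 2026, github.com/openai/math.

\bibitem{PSSW} Y. Peres, O. Schramm, S. Sheffield and D. B. Wilson, Tug-of-war and the infinity Laplacian, \emph{J. Amer. Math. Soc.} 22 (2009), 167--210.

\bibitem{QSTY} J. Qian, T. Sprekeler, H. V. Tran and Y. Yu, Optimal rate of convergence in periodic homogenization of viscous Hamilton--Jacobi equations, \emph{Multiscale Model. Simul.} 22 (2024).

\bibitem{VSC} N. Th. Varopoulos, L. Saloff-Coste and T. Coulhon, \emph{Analysis and Geometry on Groups}, Cambridge University Press, 1992.

\bibitem{Vi} C. Villani, \emph{Topics in Optimal Transportation}, American Mathematical Society, 2003.

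\bibitem{Xu} K. Xu, Infinity-harmonic functions and inverse mean curvature flow clusters, arXiv:2607.06698.

\end{thebibliography}

\end{document}
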